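\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}

\def\R{{\mathbb R}}
\def\rt{{\mathfrak t}}
\def\tN{\widetilde N}
\def\eps{\varepsilon}
\def\ah{a_{\rm h}}
\def\alh{\alpha_{\rm h}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}


\begin{document}
\title[Curvature evolution of networks]{Curvature evolution of networks with up to five triple junctions, and a counterexample with six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Curvature flow, triple junctions, multiplicity-one conjecture, type II singularities}
\subjclass{Primary 53E10; Secondary 35B40, 53A04.}

\begin{abstract}
We study the first singular time of the curvature flow of embedded planar networks, without symmetry assumptions. If at most five triple junctions approach a point, the blow-up at that point is unique and has multiplicity one, and the curvature satisfies the type I bound. The number five is optimal: we construct an embedded network with six junctions which develops a type II singularity, and whose blow-up contains two half-lines of multiplicity two. This disproves the multiplicity-one conjecture for networks. In general the multiplicity is at most two, and only unbounded edges can be double.
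\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The motion by curvature of a planar network is a basic model of grain growth. Its mathematical theory goes back to \cite{Br,BR,MNT}, and \cite{MNPS} gives a comprehensive account. Edges and regions may disappear in finite time, and one would like to describe the flow at small scales when this happens.

For a closed embedded curve the description is given by the theorems of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}. Their counterparts for a lens-shaped network, symmetric about the line containing its two unbounded edges, are due to Schn\"urer et al.\ \cite{SS} in the convex case and to Bellettini and Novaga \cite{BN} in general. In \cite{BN} it is proved that the curvature is $O((T-t)^{-1/2})$, that the region becomes convex, and that the rescaled networks converge to the self-similar lens.

Mantegazza, Novaga and Pluda \cite{MNP17} then showed that for networks with at most two triple junctions every blow-up has multiplicity one, and classified the subsequential limits. For larger networks, including trees \cite{MNP22}, the theory has been conditional on the \emph{multiplicity-one conjecture}: every blow-up of a flow of embedded networks is embedded with multiplicity one \cite{MNPS,MNP22}. Uniqueness of the blow-up is known when the limit is compact and nondegenerate \cite{PP}. Its general validity, and that of the type I bound, are among the open problems of \cite{MNPS}.

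We determine the exact number of junctions up to which these three properties hold. The terminology is explained in Section \ref{sec:not}. The first result is a consequence of Theorem \ref{th:two} below, Proposition \ref{prop:five} and Theorem \ref{th:unique}.

\begin{thm}\label{th:main}
Let $N_t$, $t\in[0,T)$, be a flow of embedded networks, and let $x_0$ be a point at positive distance from the end-points. Assume one of the following:
\begin{itemize}
\item[(i)] at most five junctions accumulate at $x_0$ as $t\to T^-$;
\item[(ii)] no cycle encloses an area tending to zero (for instance, $N_0$ is a tree).
\end{itemize}
Then $(N_t-x_0)/\sqrt{2(T-t)}$ converges, as $t\to T^-$, to a single blow-up $\Sigma$ of multiplicity one, and in a neighbourhood of $(x_0,T)$
\begin{equation}\label{eq:typeI}
|\kappa(x,t)|\le \frac{C}{|x-x_0|+\sqrt{T-t}}.
\end{equation}
If $\Sigma$ is a cone, as always in case (ii), the curvature is bounded near $x_0$. Otherwise a cycle shrinks to $x_0$, and its length is at most $C\sqrt{T-t}$.

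At an end-point of the Dirichlet problem the same conclusions hold for the doubled network, for any number of junctions, and $\Sigma$ is a cone.
\end{thm}

Thus the multiplicity-one conjecture, the uniqueness of blow-ups and the type I bound hold for all trees and for all networks with at most five junctions. In particular, the picture of \cite{BN} survives without symmetry.

\begin{cor}\label{cor:lens}
Consider a maximal solution of the Dirichlet problem consisting of two edges which join two junctions and bound a region $E_t$, and two further edges joining the junctions to end-points. Either the curvature stays bounded and an edge collapses, or $E_t$ shrinks to a point at $T=3|E_0|/(4\pi)$. In the second case the singularity is of type I, $E_t$ is uniformly convex for $t$ close to $T$, and the rescaled networks converge to one self-similar lens or fish.
\end{cor}

Our second result shows that five cannot be replaced by six. Let $\Sigma^*$ be the union of the self-similar lens and its axis. It consists of the two arcs of the lens, the segment joining their ends, and two half-lines of \emph{multiplicity two}.

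\begin{thm}\label{th:ex}
There is a smooth, connected, embedded network with six junctions and no end-points whose flow is smooth and embedded on $[0,T)$, and such that
\[
\frac{N_t}{\sqrt{2(T-t)}}\to\Sigma^*\quad\text{as }t\to T^-,
\qquad
\limsup_{t\to T^-}\sqrt{T-t}\,\max_{N_t}|\kappa|=+\infty .
\]
In particular the multiplicity-one conjecture is false, and embedded networks can develop type II singularities.
\end{thm}

The third result limits what can happen for an arbitrary network. A \emph{five-point} of a blow-up is a point $ae$, with $a>0$ and $|e|=1$, from which issue the half-line $\{se:s>a\}$, with multiplicity two, and three edges of multiplicity one making the angles $\pm2\pi/3$ and $\pi$ with $e$.

\begin{thm}\label{th:two}
Let $x_0$ be at positive distance from the end-points of a flow of embedded networks. In every blow-up at $x_0$, bounded edges have multiplicity one and unbounded edges have multiplicity at most two. If some blow-up at $x_0$ has a double edge, then some blow-up at $x_0$ has a five-point with $a\ge1$.
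\end{thm}

The threshold $a=1$ arises as follows. To first order, the gap $v$ between two sheets converging to a half-line $\{x>a\}$ solves
\[
v_\rt=v_{xx}-xv_x+v\quad\text{for }x>a,\qquad v_x=av\quad\text{at }x=a .
\]
The function $v=x$ is a stationary solution exactly when $a=1$. For $a<1$ the gap grows, which excludes the multiplicity. For $a>1$ it can decay, and the vertices of the lens lie outside the unit circle.

Excluding multiplicities through the growth of a gap is an idea from mean curvature flow \cite{LW,BK}; see \cite{BS} for curves with free boundary. The integral estimates of Section \ref{sec:reg} are local versions of those in \cite{MNT,MNP22}. The use of a \L ojasiewicz inequality follows \cite{Si,Sc,CS,PP}, although here the finite-dimensional inequality suffices. Degenerate shrinkers with two regions were found by Chang and Lue \cite{CL}. We claim no novelty for $\Sigma^*$ as a shrinker; the point is that an embedded flow converges to it. The theorem of \cite{BN} is used to prove this.

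We do not prove uniqueness of the blow-up at a general point of multiplicity two, and we do not study the flow after time $T$.

\section{Notation}\label{sec:not}
We write $B_r(y)$ for open discs, $B_r=B_r(0)$, $x\wedge y=x_1y_2-x_2y_1$, and $(r,\varphi)$ for polar coordinates. On an oriented curve, $s$ is the arclength, $\tau=(\cos\theta,\sin\theta)$ the tangent, $\nu=(-\sin\theta,\cos\theta)$ the normal and $\kappa=\theta_s$ the curvature. An integral over a disc is taken, with respect to $s$, over the part of the network in that disc.

\subsection{The geometric evolution equation}
A \emph{network} is an embedded finite graph with smooth edges. Its vertices are \emph{end-points}, of order one, or \emph{junctions}, at which three edges meet at angles $2\pi/3$. Closed edges are allowed. A \emph{cycle} is a Jordan curve in the network, and a \emph{region} is a bounded component of its complement. A \emph{flow} is a continuous family $N_t$, $t\in[0,T)$, $T<+\infty$, of networks parametrized on a fixed graph, smooth on each closed edge for $t>0$, with velocity $\kappa\nu+\lambda\tau$.

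With $D_t=\partial_t-\lambda\partial_s$ we have (see \cite{MNT})
\begin{equation}\label{eq:evol}
D_t\kappa=\kappa_{ss}+\kappa^3,\qquad D_t\kappa_s=\kappa_{sss}+4\kappa^2\kappa_s .
\end{equation}
At a junction $O$ we orient the three edges away from $O$. Then
\begin{equation}\label{eq:junction}
\sum_i\kappa_i=\sum_i\lambda_i=0,\qquad
\partial_s\kappa_i+\lambda_i\kappa_i=\omega,\qquad
|\lambda_i|\le C\max_l|\kappa_l|,
\end{equation}
where $\omega$, the angular velocity of the tangents, does not depend on $i$. For $f$ vanishing near the end-points,
\begin{equation}\label{eq:transport}
\frac{d}{dt}\int f\,ds=\int(D_tf-\kappa^2f)\,ds-\sum_O\sum_i\lambda_if_i .
\end{equation}

In the \emph{Dirichlet problem} the network lies in the closure of a bounded strictly convex domain, and its end-points, if any, are fixed on the boundary. We use the following facts \cite{MNT,MNPS,GMP}; see also \cite[Section 2]{MNP22}. Every smooth initial network has a maximal flow, unique up to reparametrization. If the maximal time is finite, then the curvature is unbounded or the length of some edge has inferior limit zero. The flow is smooth up to $t=0$ if the compatibility conditions of all orders hold. For a network without end-points this is the case if it agrees near each junction with a time slice of a smooth flow.

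If $x_0$ is an end-point of the Dirichlet problem, the \emph{doubled network} is $N_t\cup(2x_0-N_t)$. By odd reflection it is a flow which is smooth at $x_0$. It meets a supporting line of the domain at $x_0$ in the point $x_0$ only.

\begin{lem}\label{lem:area}
The area of a region, or the area enclosed by a cycle, either has a positive limit as $t\to T^-$ or equals $m\frac\pi3(T-t)$ for an integer $m\ge1$.
\end{lem}
\begin{proof}
The exterior angles of a cycle are $\pm\pi/3$. Hence the derivative $-\oint\kappa\,ds$ of the enclosed area is a constant in $\frac\pi3\mathbb Z$. The area of a region is a signed sum of such areas.
\end{proof}

\subsection{Rescaling}
Let $x_0$ be at positive distance from the end-points, and set
\[
2(T-t)=e^{-2\rt},\qquad \tN_\rt=e^{\rt}(N_t-x_0),\qquad
\rho=e^{-|x|^2/2},\qquad G(r)=\int_r^{\infty}e^{-u^2/2}\,du .
\]
We keep the symbols $s,\tau,\nu,\kappa$ on $\tN_\rt$. Its normal velocity is
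\[
W=\kappa+\langle x,\nu\rangle=\kappa-x\wedge\tau ,
\]
and for compactly supported $\zeta$
\begin{equation}\label{eq:firstvar}
\frac{d}{d\rt}\int\zeta\rho\,ds=\int(W\partial_\nu\zeta-\zeta W^2)\rho\,ds .
\end{equation}
By Lemma \ref{lem:area}, for large $\rt$ every region and every cycle of $\tN_\rt$ has, or encloses, area at least $\pi/6$.

A flow is \emph{$(n,\Lambda)$-admissible} in a disc $B$ if it has at most $n$ junctions, has no end-points in $B$, and has length at most $\Lambda r$ in every disc $B_r(y)\subset B$. Huisken's monotonicity formula \cite{Hu} holds for networks, and so does its localization with the cut-off
\[
\chi=\Big(1-\frac{|x-x_0|^2-2(T-t)}{r_0^2}\Big)_+^3
\]
(see \cite{Ec,INS,MNPS}). It implies that near $(x_0,T)$ the flow is $(n,\Lambda)$-admissible for some $n,\Lambda$. Taking $r_0$ small, we have in rescaled variables $\chi=(1-r_0^{-2}e^{-2\rt}(|x|^2-1))_+^3$ and, for large $\rt$,
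\begin{equation}\label{eq:mono}
\mathcal F(\rt):=\int_{\tN_\rt}\chi\rho\,ds,\qquad
\mathcal D(\rt):=-\mathcal F'(\rt)\ge\int_{\tN_\rt}\chi\rho W^2\,ds .
\end{equation}

\subsection{Homothetically shrinking solutions}
The solutions of $W=0$ are the geodesics of the metric $\rho^2|dx|^2$, and we call them \emph{geodesics}. Along each of them $\rho\,x\wedge\tau$ is constant. If the constant is zero, the geodesic is \emph{straight}: it lies on a line through the origin. Otherwise it is \emph{curved}: it stays in a compact subset of $\R^2\setminus\{0\}$ and, when oriented counterclockwise, $\varphi_s$ is bounded below by a positive constant. In this case $p=\kappa=x\wedge\tau>0$, as a function of $\theta$, satisfies
\begin{equation}\label{eq:p}
p'=\langle x,\tau\rangle,\qquad p''+p=1/p .
\end{equation}
The next fact is classical \cite{AL}.

\begin{lem}\label{lem:period}
Unless $p$ is constant, the zeros of $p'$ are simple, and consecutive ones are at a distance strictly between $\pi/2$ and $\pi$.
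\end{lem}
\begin{proof}
The functions $y=p'$ and $z=pp'$ solve $y''+(1+p^{-2})y=0$ and $z''+(4-2p^{-2})z=0$. Apply Sturm's comparison theorem.
\end{proof}

By \cite{CG,SS} there is exactly one embedded geodesic arc in the upper half-plane which ends on the $x_1$-axis with interior angles $\pi/3$. Together with its mirror image and two half-lines it forms the \emph{lens}. We denote by $\alh$ its part in the first quadrant. This arc starts at a point $(\ah,0)$ with $\theta=2\pi/3$ and reaches the $x_2$-axis with $\theta=\pi$.

\begin{lem}\label{lem:ah}
$\ah>1$.
\end{lem}
\begin{proof}
On $\alh$ we have $p'(2\pi/3)<0$ and $p'(\pi)=0$, so $p$ is strictly decreasing by Lemma \ref{lem:period}. As $p(2\pi/3)=\sqrt3\,\ah/2$, we get
$\ah=\int_{2\pi/3}^{\pi}|\cos\theta|\,p^{-1}\,d\theta>1/\ah$.
\end{proof}

\section{Curvature estimates in the presence of short edges}\label{sec:reg}
The constants in this section depend on $n$ and $\Lambda$, but not on the lengths of the edges.

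\begin{lem}\label{lem:path}
Let a network have at most $n$ junctions and no end-points in $B_{1/4}(y)$. Let $f$ be a function on the edges which changes sign with the orientation and satisfies $\sum_if_i=0$ at the junctions. Assume that $|f(y)|\ge\mu>0$ and $\int_{B_{1/4}(y)}f_s^2\le K$. Then either $\int_{B_{1/4}(y)}f^2\ge c(n,\mu,K)>0$, or there is an oriented cycle of length at most $1/4$ on which $f>0$.
\end{lem}
\begin{proof}
Leave $y$ in the direction in which $f>0$, and at each junction take the edge with the larger value of $f$. This value is at least half the incoming one. Put $\ell=\min\{1/4,4^{-n-1}\mu^2/K\}$. Until the path closes up or reaches length $\ell$, we have $f\ge2^{-n}\mu-\sqrt{K\ell}\ge2^{-n-1}\mu$.
\end{proof}

Fix a smooth cut-off $\eta$, equal to $1$ on $B_{1/2}$ and compactly supported in $B_1$.

\begin{lem}\label{lem:energy}
Let $N_t$, $t\in[0,t_1]$, $t_1\le1$, be smooth and $(n,\Lambda)$-admissible in $B_1$, with $|\kappa|\le1$ there. Then
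\begin{equation}\label{eq:E1}
\frac{d}{dt}\int\eta^2\kappa^2\,ds\le C-\int\eta^2\kappa_s^2\,ds .
\end{equation}
If $t_1=1$, or if $\int_{B_1}\kappa_s^2\le1$ at $t=0$, then $\int_{B_{1/2}}\kappa_s^2\le C$ at $t=t_1$.
\end{lem}
\begin{proof}
By \eqref{eq:junction}, $\sum_i\kappa_i\partial_s\kappa_i=-\sum_i\lambda_i\kappa_i^2$ is bounded. So \eqref{eq:E1} follows from \eqref{eq:evol}, \eqref{eq:transport} and an integration by parts. In the same way, with $\zeta=\eta^4$,
\[
\frac{d}{dt}\int\zeta\kappa_s^2\le-\int\zeta\kappa_{ss}^2+C\int\eta^2\kappa_s^2
-\sum_O\zeta(O)\sum_i\big(2\partial_s\kappa_i\,\partial_s^2\kappa_i+\lambda_i(\partial_s\kappa_i)^2\big).
\]
Let a dot denote the time derivative following $O$. We substitute
\[
\partial_s^2\kappa_i=\dot\kappa_i-\lambda_i\partial_s\kappa_i-\kappa_i^3,\qquad
\partial_s\kappa_i=\omega-\lambda_i\kappa_i,
\]
and use $\sum\dot\kappa_i=\sum\lambda_i=0$. The inner sum becomes $-2\sum\lambda_i\kappa_i\dot\kappa_i+O(1+|\omega|)$.

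The three complex numbers $\lambda_i+\mathrm i\kappa_i$ are obtained from one of them, $z$, by multiplication by the cube roots of unity. Therefore
\[
J:=\sum_i\lambda_i\kappa_i^2=-\tfrac34\operatorname{Re}z^3,\qquad
\sum_i\lambda_i\kappa_i\dot\kappa_i=-\tfrac34\operatorname{Re}(z^2\dot z)=\tfrac13\dot J .
\]
It follows that $H=\int\zeta\kappa_s^2-\frac23\sum_O\zeta(O)J$ satisfies
\[
H'\le-\int\zeta\kappa_{ss}^2+C\int\eta^2\kappa_s^2+C+C\sum_O\zeta(O)|\omega| .
\]
No component of the network lies inside $B_1$, since its point farthest from the origin would be a smooth point with $|\kappa|>1$. So each junction in $B_1$ is joined to $\partial B_1$ by a simple path. Along this path $\kappa_s$ has at most $n$ jumps, each bounded, by \eqref{eq:junction}. Hence, for every $\delta>0$,
\[
\zeta(O)|\omega|\le C+\int|(\zeta\kappa_s)_s|
\le\delta\int\zeta\kappa_{ss}^2+\int\eta^2\kappa_s^2+C_\delta .
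\]
Thus $H'\le C+C\int\eta^2\kappa_s^2$, and by \eqref{eq:E1} the right-hand side has bounded time integral. Moreover $|H-\int\zeta\kappa_s^2|\le C$. We conclude by integrating from a time at which $\int\eta^2\kappa_s^2\le C$; if $t_1=1$, such a time exists by \eqref{eq:E1}.
\end{proof}

\begin{prop}\label{prop:eps}
There are $\eps_0,C_0>0$ with the following property. Let $N_t$, $t\in[0,t_1]$, $t_1\le r^2$, be smooth and $(n,\Lambda)$-admissible in $B_r$, and assume that $\int_0^{t_1}\!\int_{B_r}\kappa^2\le\eps_0r$. Then
\begin{equation}\label{eq:eps}
r\sup_{B_{r/8}}|\kappa|+r^3\int_{B_{r/8}}\kappa_s^2\le C_0
\qquad\text{for }r^2/2\le t\le t_1 .
\end{equation}
If in addition $r|\kappa|\le1$ in $B_r$ and $r^3\int_{B_r}\kappa_s^2\le1$ at $t=0$, then \eqref{eq:eps} holds for all $t\in[0,t_1]$.
\end{prop}
\begin{proof}
Take $r=1$. We use a weight whose support retreats as energy is dissipated:
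\[
d(x,t)=h(t)-|x|-Me(t),\qquad e(t)=\int_0^t\!\int_{B_1}\kappa^2 .
\]
Here $h(t)=\sqrt t$ for the first statement and $h=1$ for the second. We claim that $|\kappa|d<A$ everywhere, for suitable constants $A\ge2$ and $M$.

Suppose that the value $A$ is first attained at $(x_*,t_*)$, and let $K=|\kappa(x_*,t_*)|\ge A$. For $|x-x_*|\le1/(2K)$ and $t_*-1/(2K)^2\le t\le t_*$, $t\ge0$, we have
\begin{equation}\label{eq:d}
d(x,t)\ge\frac{A}{2K}+M\big(e(t_*)-e(t)\big),
\end{equation}
and so $|\kappa|\le2K$. Dilate this cylinder by the factor $2K$. If it is cut short by the initial time, we are in the second case, and the dilated initial datum has $|\kappa|\le1/(2A)$ and $\int\kappa_s^2\le1$. So Lemma \ref{lem:energy} applies in both cases.

At the final time we apply Lemma \ref{lem:path} with $f=\kappa$ and $\mu=1/2$. Its second alternative is impossible, because such a cycle would have $\oint\kappa\ge\pi/3$. Hence $\int\eta^2\kappa^2\ge2c$, with $c=c(n,\Lambda)>0$. By \eqref{eq:E1} there is $\delta=\delta(n,\Lambda)\in(0,1)$ such that $\int\eta^2\kappa^2\ge c$ during the last $\delta$ units of dilated time. At these times $\max_{B_1}|\kappa|\ge c':=\sqrt{c/\Lambda}$. If $A\ge1/c'$, the initial time is not among them.

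Going back by $\delta$ thus gives $e(t_*)-e(t)\ge c\delta/(2K)$. By \eqref{eq:d}, the dilated curvature at that time is at most $A/(Mc\delta)$. This is less than $c'$ if $M$ is large, which proves the claim.

Now let $\eps_0=1/(8M)$. Then $d\ge1/8$, and so $|\kappa|\le8A$, in $B_{1/4}$ for $t\ge1/4$, respectively for $t\ge0$. The bound on $\kappa_s$ follows from Lemma \ref{lem:energy}, applied at the scale $1/(8A)$.
\end{proof}

\begin{cor}\label{cor:slow}
Let $\tN^j_\rt$, $\rt\in[\rt'_j,\rt_j]$, be smooth rescaled flows, $(n,\Lambda)$-admissible in discs exhausting the plane, whose cycles enclose areas at least $\pi/6$. Suppose that $\int_{\rt_j'}^{\rt_j}\!\int_{B_R}W^2\to0$ for every $R$. Assume either that $\rt_j-\rt'_j\ge1$, or that at the times $\rt'_j$ we have $W\to0$ locally uniformly and $\kappa_s$ is locally bounded uniformly in $j$. Then $W\to0$ locally uniformly at the times $\rt_j$.
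\end{cor}
\begin{proof}
We may assume that $\rt_j-\rt'_j\le1$. Undo the rescaling, so that $x_0=0$ and $2(T-t)=1$ at the initial time. Then $\Phi=2(T-t)\kappa+\langle x,\nu\rangle$ is comparable to $W$.

On a parabolic cylinder of radius $r$ over $B_R$ we have $\iint\kappa^2\le o(1)+C(R)r^3$. For small $r$, Proposition \ref{prop:eps} bounds $\kappa$ and $\int\kappa_s^2$ locally. In the first case the bound holds on a final time interval of fixed length, and in the second it holds on the whole interval.

A computation gives $D_t\Phi=\Phi_{ss}+\kappa^2\Phi$. At a junction, $\sum\Phi_i=0$ and $\partial_s\Phi_i=2(T-t)\omega+O(1)$. As in \eqref{eq:E1}, we obtain $\frac{d}{dt}\int\zeta^2\Phi^2\le C(\zeta)$ for every cut-off $\zeta$. Since $\iint\zeta^2\Phi^2\to0$, and in the second case $\int\zeta^2\Phi^2\to0$ initially, it follows that $\int\zeta^2\Phi^2\to0$ at the final time.

Finally apply Lemma \ref{lem:path} with $f=W$. By the isoperimetric inequality there are no cycles of length at most $1/4$.
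\end{proof}

\section{Blow-ups and their multiplicity}\label{sec:mult}
Let $x_0$ be at positive distance from the end-points. By \eqref{eq:mono} and Corollary \ref{cor:slow},
\begin{equation}\label{eq:Wto0}
\lim_{\rt\to+\infty}\ \sup_{\tN_\rt\cap B_R}|W|=0\qquad\text{for every }R .
\end{equation}
In particular the curvature of $\tN_\rt$ is locally bounded, and the speed of its junctions tends to zero locally uniformly.

\subsection{Structure of the limits}
The limits in the next proposition are the \emph{blow-ups} at $x_0$. They are degenerate regular shrinkers in the sense of \cite{MNPS}, and they may be empty.

\begin{prop}\label{prop:structure}
Every sequence $\rt_j\to+\infty$ has a subsequence along which $\tN_{\rt_j}$ converges to a closed set $\Sigma$ in the following sense. Let $\mathcal V$ be the finite set of limits of junctions, which we call \emph{vertices}.
\begin{itemize}
\item[(a)] The components of $\Sigma\setminus\mathcal V$, called \emph{edges}, are embedded geodesics. Each is locally the $C^2$ limit of a constant number of disjoint graphs. These are its \emph{sheets}, and their number is its \emph{multiplicity}.
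\item[(b)] If $y\in\mathcal V$ and $r$ is small, then $\tN_{\rt_j}\cap B_r(y)$ is a tree for large $j$. Its inner edges shrink to $y$. Its other edges, the \emph{branches}, converge in $C^2$ to geodesic arcs issuing from $y$, whose unit tangents at $y$ have sum zero. If the path joining two consecutive branches contains $q$ junctions, then $q\le3$ and the two limit arcs form the angle $\pi-q\pi/3$.
\item[(c)] All edges at $y$ have multiplicity one if and only if $y$ is the limit of one junction (a \emph{triple point}) or of two (a \emph{cross}, with angles $\pi/3$ and $2\pi/3$).
\end{itemize}
\end{prop}
\begin{proof}
We may assume that each junction converges or diverges. By \eqref{eq:Wto0} and the length bound, the network consists locally of boundedly many arcs, each of which subconverges to a point or, in $C^2$, to a geodesic. Limits of disjoint arcs do not cross, and tangent geodesics coincide. This proves (a).

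Let $y\in\mathcal V$, and take $r$ so small that all limit arcs meeting $B_r(y)$ contain $y$ and are almost straight there. By the area bound, $B_r(y)$ contains no cycle. Consider a component of $\tN_{\rt_j}\cap B_r(y)$ containing a junction. It is a tree whose inner edges shrink to $y$. Summing the angle conditions over its junctions shows that the limit tangents of the branches have sum zero.

The path between two consecutive branches and an arc of $\partial B_r(y)$ bound a disc, with interior angle $2\pi/3$ at each of the $q\ge1$ junctions. Apply the Gauss--Bonnet formula, and let first $j\to\infty$ and then $r\to0$. We find that the limit angle is $\pi-q\pi/3$, so that $q\le3$.

Any other component would be confined, in the limit, to one of these sectors, of opening at most $2\pi/3$. This is impossible both for an arc through $y$ and for a tree of the kind just described. So (b) holds.

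A tree with at least three junctions has two adjacent inner edges, and they lie on a path with $q=3$. Conversely, $q=3$ requires three junctions. This proves (c).
\end{proof}

Two adjacent sheets of a multiple edge are therefore joined, at a vertex, by a \emph{cap}: a path with three junctions and two short edges.

\begin{prop}\label{prop:edges}
Let $\Sigma$ be a blow-up.
\begin{itemize}
\item[(a)] Its bounded edges have multiplicity one. Its unbounded edges are straight.
\item[(b)] If it has no curved edge, it is a cone: the empty set, a line through the origin, or a union of half-lines with the origin as only vertex.
\item[(c)] Otherwise it contains a closed path of curved edges which meets every half-line issuing from the origin. In this case some cycle of $N_t$ encloses an area tending to zero, and every multiple edge of $\Sigma$ is the double half-line of a five-point.
\end{itemize}
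\end{prop}
\begin{proof}
A bounded edge has finite length, so it is closed or has both ends in $\mathcal V$. Two adjacent sheets over it, with their caps, would bound a region of $\tN_{\rt_j}$ whose area tends to zero. This contradicts Lemma \ref{lem:area}. Curved geodesics are bounded, so (a) follows. At a vertex $y\ne0$ some edge is not radial, which gives (b).

Orient the curved edges counterclockwise. At a vertex $y$ we have $\sum y\wedge\tau_i=0$, summed over the limits of the branches. Straight edges contribute zero, while outgoing and incoming curved edges contribute with opposite signs. So a curved edge can always be continued by another one, and we obtain an oriented closed path along which $\varphi$ increases. It is the limit of cycles of $\tN_{\rt_j}$ with bounded area, and Lemma \ref{lem:area} applies.

A multiple edge is unbounded and does not meet this path. Hence it has the form $\{se:s>a\}$ with $a>0$, and the other edges at $ae$ are simple. They make with $e$ angles which are multiples of $\pi/3$. The $e$-component of the balancing condition shows that the multiplicity is at most $1+\frac12+\frac12$, with equality only at a five-point.
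\end{proof}

\subsection{Growth of the gap between two sheets}
Let $\tN_{\rt_j}\to\Sigma$. Suppose that, after a rotation, $\Sigma$ has the multiple edge $\{(x,0):x>a\}$, where
\begin{equation}\label{eq:a}
0\le a<1\qquad\text{or}\qquad a=-\infty .
\end{equation}
By \eqref{eq:firstvar} and \eqref{eq:Wto0}, the same convergence holds at times $\rt_j+O(1)$. So two adjacent sheets can be followed over such time intervals as graphs $u^-<u^+$. Let $v=u^+-u^-$; we omit the index $j$.

\begin{lem}\label{lem:growth}
For every compact $I\subset(a,+\infty)\cap[-2,2]$ and every sufficiently large $L$, we have $\min_Iv(\cdot,\rt_j)\ge10\,v(3/2,\rt_j-L)$ for large $j$.
\end{lem}
\begin{proof}
The sheets solve $u_\rt=u_{xx}/(1+u_x^2)-xu_x+u$ and tend to zero in $C^2$. Hence
\begin{equation}\label{eq:v}
v_\rt=(1+o(1))v_{xx}-(x+o(1))v_x+v ,
\end{equation}
where $o(1)\to0$ as $j\to\infty$, uniformly for bounded $x$ and $\rt-\rt_j$. Shift time so that $\rt_j-L$ becomes $0$, and normalize $v(3/2,0)=1$. Assume first that $a\ge0$.

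\smallskip\noindent{\it Step 1. The boundary condition.} Let $x_*(\rt)=a+o(1)$ be the larger of the abscissae of the two junctions at which the sheets end. Let $\Gamma$ be the path from $(x_*,u^+)$ around the cap to $(x_*,u^-)$. The directions of the two short edges tend to $4\pi/3$ and $5\pi/3$, so $\Gamma$ has length $O(v(x_*))$. The three corners account for a turning of $\pi$, and therefore
\[
\arctan u_x^--\arctan u_x^+=\int_\Gamma\kappa\,ds
=\int_\Gamma(x\wedge\tau+W)\,ds=-(a+o(1))\,v
\]
at $x_*$. Thus
\begin{equation}\label{eq:robin}
v_x=(a+o(1))\,v\qquad\text{at }x=x_* .
\end{equation}

\smallskip\noindent{\it Step 2. A lower bound up to the cap.} Let $w=x-\eps x^2+3\eps$, so that
\[
w''-xw'+w=\eps(1+x^2).
\]
Since $a<1$, we can fix $\eps>0$ so small that $w'(a)>aw(a)>0$ or $a=0$, and that the positive zero $X$ of $w$ exceeds $2$. In both cases $w(a)>0$ and $w'(a)>aw(a)$.

By the parabolic Harnack inequality \cite{KS}, $v>c$ on $[a+\frac1{10},X]\times[1,2]$, with $c>0$ independent of $L$ and of large $j$. On $[x_*,a+\frac1{10}]\times[1,2]$ we compare $v$ with
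\[
\underline v=c\big(e^{10(x-a)-1}+\rt-2\big).
\]
This function is nonpositive at $\rt=1$ and at most $c$. Where it is positive it is a strict subsolution of \eqref{eq:v}, and at $x_*$ we have $\underline v_x>3c$. By \eqref{eq:robin} it cannot touch $v$ from below. Hence $v(\cdot,2)\ge c/3$ on $[x_*,X]$.

\smallskip\noindent{\it Step 3. Growth.} For small $\sigma>0$ and large $j$, the function $\underline v=c'e^{\sigma\rt}w$ is a strict subsolution of \eqref{eq:v} on $[x_*,X]$. It vanishes at $X$, and $\underline v_x>(a+o(1))\underline v$ at $x_*$. By Step 2 it lies below $v$ at $\rt=2$, for some $c'>0$ independent of $L$. So it stays below $v$ until $\rt=L$, and it suffices to take $L$ large.

\smallskip
If $a=-\infty$, use the Harnack inequality on $[-3,3]$ and Step 3 with $w=9-x^2$, for which $w''-xw'+w=7+x^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
The statement on bounded edges is Proposition \ref{prop:edges}(a). Let $m\in\{2,3\}$. We claim that if, in all blow-ups at $x_0$, every edge of multiplicity at least $m$ satisfies \eqref{eq:a} up to rotation, then there are no such edges.

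Let $D(\rt)\in(0,+\infty]$ be the infimum of the diameters of the sets of $m$ points of $\tN_\rt\cap\overline B_2$ whose mutual distances along the network are at least $1$. It is bounded away from zero on compact time intervals. If an edge as above exists, the points of its sheets with abscissa $3/2$ show that $\liminf_{\rt\to\infty}D=0$. We can then choose $\rt_j\to\infty$ with
\[
D(\rt_j)\to0,\qquad D(\rt_j)\le2D(\rt)\quad\text{for }\rt_0\le\rt\le\rt_j ,
\]
where $\rt_0$ is fixed.

Pass to a blow-up along $\rt_j$, and take $m$-tuples of diameter at most $2D(\rt_j)$ converging to a point $z$. By Proposition \ref{prop:structure}(b), $z$ is not a vertex. So the $m$ points lie on distinct sheets of an edge, which satisfies \eqref{eq:a}.

Consider the vertical gap between the highest and the lowest of these sheets. At time $\rt_j$ it is at most $4D(\rt_j)$ at the abscissa of one of the $m$ points. At time $\rt_j-L$ and $x=3/2$ it is at least $D(\rt_j-L)\ge D(\rt_j)/2$. Summing Lemma \ref{lem:growth} over the adjacent sheets in between, we get $4D(\rt_j)\ge5D(\rt_j)$. This contradiction proves the claim.

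By Proposition \ref{prop:edges}, a multiple edge satisfies \eqref{eq:a} unless it is the double half-line of a five-point with $a\ge1$. The claim with $m=3$ shows that multiplicities are at most two. With $m=2$ it gives the last assertion.
\end{proof}

\subsection{Networks with at most five junctions}

\begin{prop}\label{prop:five}
If a blow-up has a five-point with $a\ge1$, then at least six junctions converge to its vertices.
\end{prop}
\begin{proof}
Suppose that there are at most five. The five-point $A=(a,0)$ accounts for three of them, so the other vertices are one cross or at most two triple points. By Proposition \ref{prop:edges}(c), the straight edge leaving $A$ towards the origin ends at a vertex $B=(b,0)$, with $b<a$.

If $B$ is a cross, then $\Sigma$ contains the whole $x_1$-axis. The two curved edges at $A$ are mirror images of each other, and both must end at $B$. But a cross is not symmetric about either of its lines.

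So $B$ is a triple point, and there is at most one further vertex $Z$, also a triple point. By reflection we may assume that $Z$ is not in the open upper half-plane.

\smallskip\noindent{\it Case 1: $b=0$.} The other two edges at $B$ are straight. By Proposition \ref{prop:edges}(c) each of them ends at a vertex, and this requires two further vertices.

\smallskip\noindent{\it Case 2: $b>0$.} Each of $A$ and $B$ has one incoming and one outgoing curved edge. By counting, $Z$ has one of each kind or none. So the curved edges form disjoint Jordan curves on which $\varphi$ is monotone. Let $\Gamma_A$ and $\Gamma_B$ be those through $A$ and $B$; then $\Gamma_B$ lies inside $\Gamma_A$. Each encloses the area
\[
\tfrac12\oint x\wedge\tau\,ds=\tfrac12\oint\kappa\,ds=\pi-\tfrac12\sum(\text{exterior angles}).
\]
The exterior angles at $A$ and $B$ are $\pi/3$. If $Z$ lies on one of the two curves, its third edge is straight and cannot end at a vertex, so it is unbounded. Then $Z\in\Gamma_A$, with exterior angle $\pi/3$. Hence $\Gamma_B$ encloses the area $5\pi/6$ and $\Gamma_A$ at most $5\pi/6$, which is absurd.

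\smallskip\noindent{\it Case 3: $b<0$.} The upper edge at $B$ is curved and meets no vertex before it reaches the positive $x_1$-axis. So it ends at $A$. Oriented from $A$ to $B$, it has $\theta-\varphi=2\pi/3$ at both ends. Thus $\theta$ runs over an interval of length $\pi$, and $p'<0$ at both ends.

By Lemma \ref{lem:period}, $p'$ has at least two interior zeros. So $r$ passes through its minimum and then through its maximum. Conservation of $\rho\,x\wedge\tau$ gives $|b|e^{-b^2/2}=ae^{-a^2/2}$, and since $a\ge1$ this forces $|b|\le a$. Hence after its maximum $r$ decreases again to the value $a$, where $(p,p')$ returns to its initial value. The period of $p$ is then at most $\pi$, contrary to Lemma \ref{lem:period}.
\end{proof}

\section{Blow-ups of multiplicity one: uniqueness and the type I bound}\label{sec:unique}
The goal of this section is the following theorem.

\begin{thm}\label{th:unique}
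Suppose that one blow-up $\Sigma$ at $x_0$ has multiplicity one. Then $\tN_\rt\to\Sigma$ as $\rt\to+\infty$, and \eqref{eq:typeI} holds. If $\Sigma$ is a cone, the curvature is bounded near $(x_0,T)$.
\end{thm}

We need a form of pseudolocality; compare \cite[Theorem 1.5]{INS}.

\begin{lem}\label{lem:pseudo}
There is $\varrho>1$ with the following property. Let a flow have no end-points in $B_\varrho$, and let $N_0\cap B_\varrho$ be contained in a graph over the $x_1$-axis with Lipschitz constant $1/\varrho$. Then, for $0<t\le1/2$, the set $N_t\cap B_1$ contains no junctions, satisfies $|\kappa|\le1/\sqrt t$, and its tangent lines make angles less than $\pi/4$ with the axis.
\end{lem}
\begin{proof}
Take counterexamples with $\varrho_j\to\infty$, and rescale them so that the conclusion fails at $(0,1)$. By the localized monotonicity formula, the Gaussian density ratios are at most $1+o(1)$ on compact sets. A junction has density $3/2$, so there are none.

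White's theorem \cite{Wh} states that a smooth flow whose density ratios are close enough to $1$ has uniform interior curvature bounds. So a subsequence converges smoothly, for $0<t\le1$, to a flow with density ratios at most $1$. By the monotonicity formula this flow is a static line. By comparison with shrinking circles it lies within bounded distance of a horizontal line, so it is horizontal. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Let $\tN_{\rt_j}\to\Sigma$. Fix $R\ge8\varrho$ so large that $\Sigma\setminus B_{R/2}$ consists of $m\ge0$ radial half-lines at mutual distances greater than $4\varrho$. Put
\[
\Delta(\rt)=\sup\Big\{\Big|\int_{\tN_\rt}\zeta\rho-\int_\Sigma\zeta\rho\Big| :\ \zeta\in C_c^1(B_{3R}),\ \|\zeta\|_{C^1}\le1\Big\}.
\]
By Proposition \ref{prop:structure} and compactness, if $\Delta(\rt)$ is small and $\rt$ is large, then $\tN_\rt$ is as close as we wish to $\Sigma$ in $B_{2R}$, in the sense of that proposition. In particular each cross is replaced by two junctions and a short edge, whose direction is close to one determined by the cross.

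Fix a small $\delta>0$, and let $[\rt_j,\rt_j^*)$ be the maximal interval on which $\Delta<\delta$. By \eqref{eq:firstvar} and \eqref{eq:Wto0}, $\Delta(\rt_j+L)\to0$ for every $L$, and $\rt_j^*-\rt_j\to\infty$. Below, $j$ is large, $\rt\in[\rt_j,\rt_j^*)$, $Y=Re^{\rt-\rt_j}$, and constants do not depend on $j$.

\smallskip\noindent{\it Step 1. The set $\tN_\rt\cap\{R\le|x|\le Y\}$ consists of $m$ arcs joining the two boundary circles.}

For $\rt'\in[\rt_j,\rt]$, apply Lemma \ref{lem:pseudo} to the flow starting from $\tN_{\rt'}$, around each point of $\partial B_R$. At all later times this flow has no junction on $\partial B_R$ and is transversal to it. So it meets $\partial B_R$ in exactly $m$ points. In $\tN_\rt$ this circle has become the circle of radius $Re^{\rt-\rt'}$, and these radii fill $[R,Y]$.

\smallskip\noindent{\it Step 2. Estimates on these arcs.} Orient one of them outwards and let $\psi=\theta-\varphi$. Then $r_s=\cos\psi$ and $\psi_s=W+(r-1/r)\sin\psi$, whence
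\[
\big(\rho(1-\cos\psi)\big)_s=\rho(1-\cos\psi)\Big(r-\frac{1+\cos\psi}{r}\Big)+\rho W\sin\psi
\ge\tfrac12\rho(1-\cos\psi)-\rho W^2 .
\]
We integrate, noting that $\chi\ge1/2$ on $B_Y$ and $\int\rho\cos\psi\,ds\le G(R)$. With $\mathcal E=\mathcal D+e^{-Y^2/2}$ we obtain
\begin{equation}\label{eq:ends}
\psi^2\le C\mathcal E\quad\text{on }\partial B_R,\qquad
\int_{\rm arc}\rho\,ds\le G(R)+C\mathcal E .
\end{equation}

\smallskip\noindent{\it Step 3. A \L ojasiewicz inequality.} We work in the analytic metric $\rho^2|dx|^2$. Cut $\Sigma\cap\overline B_R$ into short arcs, using as \emph{nodes} the vertices, the points on $\partial B_R$, and finitely many other points. Each cross counts as two nodes $y,y'$, joined by an arc of length zero.

The positions of the nodes are our parameters, except that at a cross we write $y'=\exp_y(\ell e)$ and use $y$, $\ell\in\R$ and the unit vector $e$. Let $\xi$ denote all the parameters, and $\xi_0$ their value for $\Sigma$; at a cross this is $\ell=0$, with $e$ the limit direction of the short edge. Define $f(\xi)$ as the sum of the following terms:
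\begin{itemize}
\item[-] the distance between the ends of each nontrivial arc;
\item[-] the number $\ell$, for each cross;
\item[-] $G(|y|)$, for each of the $m$ outer nodes $y$.
\end{itemize}
Then $f$ is analytic near $\xi_0$, and $f(\xi_0)=\int_\Sigma\rho=\lim_{\rt\to\infty}\mathcal F$. By \L ojasiewicz's gradient inequality \cite{Lo}, there is $\beta\in(1/2,1)$ such that
\begin{equation}\label{eq:loj}
|f(\xi)-f(\xi_0)|\le C|\nabla f(\xi)|^{2\beta}\qquad\text{near }\xi_0 .
\end{equation}

Choose corresponding nodes on $\tN_\rt$, with the outer ones on $\partial B_R$. They define a point $\xi$ near $\xi_0$, with all $\ell>0$. We compare each arc $\Gamma$ of $\tN_\rt$ between two nodes with the short geodesic having the same ends.

Prolong this geodesic backwards by a fixed small amount. Let $h$ be the distance from the point so obtained, and let $\vartheta$ be the angle between $\Gamma$ and $\nabla h$. The integral curves of $\nabla h$ are geodesics, so $|\vartheta_s|\le|W|+C|\vartheta|$. The two ends of $\Gamma$ lie on the same integral curve, so $\vartheta$ vanishes somewhere by Rolle's theorem. Hence $\vartheta^2\le C\mathcal D$ on $\Gamma$, however short $\Gamma$ is. Moreover, the weighted length of $\Gamma$ exceeds that of the geodesic by $\int_\Gamma(1-\cos\vartheta)\rho\,ds\le C\mathcal D$.

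The unit tangents of $\tN_\rt$ have sum zero at each node. So the first variation formula and \eqref{eq:ends} give
\[
|\nabla f(\xi)|^2\le C\mathcal E,\qquad \int_{B_Y}\rho\,ds\le f(\xi)+C\mathcal E .
\]
The length bound gives $\mathcal F\le\int_{B_Y}\rho\,ds+Ce^{-2\rt}+Ce^{-Y^2/4}$. Using \eqref{eq:loj} and the boundedness of $\mathcal F$, we conclude that
\[
0\le\mathcal F-f(\xi_0)\le C\mathcal D^\beta+Ce^{-(\rt-\rt_j)} .
\]

\smallskip\noindent{\it Step 4. Convergence.} The function $E=\mathcal F-f(\xi_0)+e^{-(\rt-\rt_j)}$ satisfies $E\le C(-E')^\beta$ and $\mathcal D\le-E'$. Hence $\sqrt{\mathcal D}\le-CE'E^{-1/(2\beta)}$, and
\[
\int_{\rt_j+L}^{\rt_j^*}\big(\mathcal D+\sqrt{\mathcal D}\,\big)\,d\rt\le C\,E(\rt_j+L)^{1-1/(2\beta)} .
\]
The right-hand side is arbitrarily small if first $L$ and then $j$ are large. By \eqref{eq:firstvar}, $\Delta\le\delta/2$ on $[\rt_j+L,\rt_j^*)$, so that $\rt_j^*=+\infty$. Using \eqref{eq:firstvar} again, $\int\zeta\rho\,ds$ converges for every test function $\zeta$. So $\Sigma$ is the only blow-up.

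\smallskip\noindent{\it Step 5. Curvature bounds.} In $B_{2R}$ the curvature of $\tN_\rt$ is bounded, by \eqref{eq:Wto0}. For $2R\le|x|\le Y$, the application of Lemma \ref{lem:pseudo} in Step 1 gives $|\kappa|\le2R/|x|$, since the elapsed time is at least $3/8$. The disc $B_Y$ corresponds to a fixed disc around $x_0$, so \eqref{eq:typeI} follows.

If $\Sigma$ is a cone, then $\kappa\to0$ locally uniformly on $\tN_\rt$. Together with $|\kappa|\le C/(1+|x|)$ and the length bound, this gives $\int_{B_Y}\kappa^2\to0$. In the original variables we obtain
\[
\int_{T-r^2}^{T}\int_{B_r(x_0)}\kappa^2\,ds\,dt=o(r)\qquad\text{as }r\to0,
\]
and Proposition \ref{prop:eps} bounds the curvature near $(x_0,T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
In case (ii) all blow-ups are cones, by Proposition \ref{prop:edges}(c). The same holds at an end-point, because a cycle of the doubled network cannot wind around $x_0$ without crossing the supporting line. In case (i) we apply Proposition \ref{prop:five}.

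In all cases no blow-up has a five-point with $a\ge1$. So all blow-ups have multiplicity one by Theorem \ref{th:two}, and Theorem \ref{th:unique} applies. If $\Sigma$ is not a cone, the closed path of Proposition \ref{prop:edges}(c) is the limit of the required cycle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
Suppose that the curvature is unbounded. By Theorem \ref{th:main} and compactness, the type I bound holds on the whole network, and at some point $x_0$ the blow-up is not a cone. Then $\partial E_t$ shrinks to $x_0$, and $\frac{d}{dt}|E_t|=-4\pi/3$ gives the value of $T$.

The two outer edges converge to radial half-lines. The junctions cannot form a cross, since these half-lines would then leave a point other than the origin at an angle $\pi/3$. So $\Sigma$ is a shrinker with two triple points, one region and two half-lines. By \cite{CG,SS} it is a lens or a fish. Its two arcs are curved geodesics, so the $C^2$ convergence gives uniform convexity.
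\end{proof}

\section{An example with six junctions}\label{sec:ex}
In this section we prove Theorem \ref{th:ex}. We consider networks symmetric about both axes, as in Figure \ref{fig}. In the closed first quadrant they consist of
\begin{itemize}
\item[-] the segment from the origin to a junction $O=(a,0)$;
\item[-] an edge $\beta$ from $O$ to a second junction $P=(P_1,P_2)$, leaving $O$ with $\theta=\pi/3$;
\item[-] an arc $\alpha$ from $P$ to the $x_2$-axis, and an arc $\gamma$ from $P$ to a point $Q$ of the $x_1$-axis, both meeting the axis orthogonally.
\end{itemize}
There are two regions with four corners and two with three corners. We give them the initial areas $\pi/3$ and $\pi/2$ respectively. Their areas decrease at the rates $2\pi/3$ and $\pi$, so all four would vanish at $T=1/2$.

We rescale about the origin with this value of $T$. Then $\tN_0=N_0$, and the four areas are constant in $\rt$. By uniqueness the flow keeps its symmetries, so by embeddedness the interiors of $\alpha,\beta,\gamma$ stay in the open quadrant.

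\begin{figure}[ht]
\begin{tikzpicture}[scale=0.95]
\draw (-1.2,0)--(1.2,0);
\foreach \x in {1,-1} \foreach \y in {1,-1} {
\draw[xscale=\x,yscale=\y] (1.2,0)--(1.33,0.23) to[out=120,in=0] (0,0.85);
\draw[xscale=\x,yscale=\y] (1.33,0.23)--(2.8,0.23) arc (90:0:0.23);}
\node at (0.98,-0.2) {\footnotesize $O$};
\node at (1.47,0.45) {\footnotesize $P$};
\node at (3.25,0) {\footnotesize $Q$};
\node at (0.75,0.95) {\footnotesize $\alpha$};
\node at (2.3,0.43) {\footnotesize $\gamma$};
\begin{scope}[shift={(6.6,0)}]
\draw (-1.2,0)--(1.2,0);
\foreach \x in {1,-1} \foreach \y in {1,-1} {
\draw[xscale=\x,yscale=\y] (1.2,0) to[out=120,in=0] (0,0.62);}
\draw[double] (1.2,0)--(2.6,0);
\draw[double] (-1.2,0)--(-2.6,0);
\end{scope}
\end{tikzpicture}
\caption{\small The initial network (left; $\beta$ is the short edge $OP$) and its blow-up $\Sigma^*$ (right).}
\label{fig}
\end{figure}

The theorem of \cite{BN} enters through the following minimality property of the lens.

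\begin{lem}\label{lem:min}
Let $\Gamma$ be a piecewise smooth embedded arc which joins $(a,0)$, $a>0$, to the positive $x_2$-axis through the open first quadrant and cuts off the area $\pi/6$. Then
\[
\int_\Gamma\rho\,ds+\tfrac12G(a)\ge\int_{\alh}\rho\,ds+\tfrac12G(\ah).
\]
\end{lem}
\begin{proof}
By approximation, followed by a dilation restoring the area, we may assume that $\Gamma$ is smooth, is horizontal near the $x_2$-axis, and starts with a segment of direction $2\pi/3$. Reflect it in both axes and add two half-lines. We obtain an embedded symmetric lens-shaped network of area $2\pi/3$, satisfying the compatibility conditions of \cite{BN}.

By \cite[Theorem 1.1]{BN}, its region shrinks to a point and the rescaled networks converge in $C^2$ to the lens. By symmetry the point is the origin, and by the value of the area the extinction time is $1/2$. The inequality is then Huisken's monotonicity formula, divided by four.
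\end{proof}

We shall also use the following observation twice.

\begin{lem}\label{lem:identify}
Consider a sequence of networks of the above type with $W\to0$ locally uniformly, $1\le a\le\ah+1$, and the length of $\beta$ tending to zero. Then $a\to\ah$ and $\alpha\to\alh$.
\end{lem}
\begin{proof}
Along a subsequence, $\alpha$ converges on bounded arclength intervals to the geodesic leaving $(\lim a,0)$ with $\theta=2\pi/3$. This geodesic is curved, so it crosses the $x_2$-axis transversally after a finite length. The arcs $\alpha$ stay in the quadrant and end orthogonally on that axis, so the first crossing is orthogonal. By the uniqueness of the lens, the limit arc is $\alh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Unless otherwise stated, $a,O,P,Q,\alpha,\beta,\gamma$ refer to the rescaled network. Let $\theta_P$ be the tangent angle of $\gamma$ at $P$. By the angle conditions,
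\begin{equation}\label{eq:thetaP}
\theta_P=\int_\beta\kappa\,ds=\int_\beta r^2\,d\varphi+\int_\beta W\,ds .
\end{equation}

\smallskip\noindent{\it Step 1. The initial data.} For large $j$ let $O=(\ah,0)$, and let $\beta$ be the geodesic of length $1/j$ leaving $O$ with $\theta=\pi/3$. From its end $P$ draw two geodesic arcs of fixed small length, so that the three angles at $P$ are $2\pi/3$. They converge smoothly to initial pieces of $\alh$ and of the half-line $\{x_1\ge\ah,\ x_2=0\}$. The second lies above the axis, by \eqref{eq:thetaP} and Lemma \ref{lem:ah}.

Extend the first to an arc $\alpha$ converging smoothly to $\alh$, such that $\beta\cup\alpha$ cuts off the area $\pi/6$. Extend the second to a long graph $\gamma$ of a positive function, such that the area below $\beta\cup\gamma$ is $\pi/4$. We take this function to have boundedly many intervals of monotonicity, and to tend to zero uniformly and, on compact sets, smoothly. We make both extensions smooth across the axes after reflection.

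The resulting networks $N_0^j$ are pieces of exact self-similar solutions near their junctions, so their flows are smooth up to $t=0$. Their length ratios are uniformly bounded, and by the monotonicity formula the same is true at later times. At $\rt=0$ we have $W\to0$ locally uniformly, $\kappa_s$ is locally bounded uniformly in $j$, and
\begin{equation}\label{eq:F0}
\int_{N^j_0}\rho\,ds\to\int_{\Sigma^*}\rho\,ds
=4\Big(\tfrac12G(0)+\int_{\alh}\rho\,ds+\tfrac12G(\ah)\Big),
\end{equation}
with multiplicities counted. There are $\eps_j\to0$ such that, at $\rt=0$,
\begin{equation}\label{eq:trap}
\varphi<\eps_j\ \text{ on }\beta\cup\gamma,\qquad
1<a<\ah+1,\qquad
|\theta-\pi/3|<\pi/12\ \text{ on }\beta .
\end{equation}

\smallskip\noindent{\it Step 2. For large $j$, \eqref{eq:trap} holds as long as the flow exists.}

Otherwise, along a subsequence, let $\rt_j>0$ be the first time at which it fails. At this time the weak inequalities hold. So $r$ and $\varphi$ increase along $\beta$, and the length of $\beta$ is at most $C\varphi(P)\le C\eps_j$.

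The area $\pi/4$ below $\beta\cup\gamma$ lies in a sector of opening $\eps_j$. Hence $\max_\gamma r\to\infty$, and $\int_\gamma\rho\,ds\ge G(a)-o(1)$. Applying Lemma \ref{lem:min} to $\beta\cup\alpha$, we get
\[
\frac14\int_{\tN^j_{\rt_j}}\rho\,ds
\ge\frac12\big(G(0)-G(a)\big)+\int_{\beta\cup\alpha}\rho\,ds+G(a)-o(1)
\ge\frac14\int_{\Sigma^*}\rho\,ds-o(1).
\]
By \eqref{eq:F0} and the monotonicity formula, $\int_0^{\rt_j}\!\int\rho W^2\to0$. Corollary \ref{cor:slow} now shows that $W\to0$ locally uniformly at the times $\rt_j$.

By Lemma \ref{lem:identify}, $a\to\ah>1$. Also $\theta\to\pi/3$ on $\beta$, since its length tends to zero and its curvature is bounded. So the condition that fails is the first one, that is, $\max_{\beta\cup\gamma}\varphi=\eps_j$. Now \eqref{eq:thetaP} gives
\[
\theta_P=(\ah^2+o(1))\,\varphi(P)>\varphi(P),\qquad \theta_P\to0 .
\]
Thus $\varphi$ increases along $\beta$ and keeps increasing along $\gamma$ near $P$. As $\varphi(Q)=0$, the maximum is attained at an interior point of $\gamma$. There $\gamma$ touches, for the first time, a line through the origin, which is a static solution. This contradicts the strong maximum principle.

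\smallskip
From now on we fix a large $j$.

\smallskip\noindent{\it Step 3. The maximal time is $T=1/2$.}

The areas show that it is at most $1/2$. Suppose that it is $T'<1/2$. In this step we use the original variables. No cycle encloses an area tending to zero as $t\to T'$. By Theorem \ref{th:main}(ii), the curvature is bounded and all blow-ups at time $T'$ have multiplicity one. So the junctions have bounded speed and converge, and some edge collapses.

By \eqref{eq:trap}, $P_1\ge a\ge\sqrt{1-2T'}$. So neither the central segment nor the edge containing $\alpha$ collapses. If $\beta$ or the edge containing $\gamma$ does, then $P_2\to0$. By \eqref{eq:trap}, the three junctions $O$ and $(P_1,\pm P_2)$ then have the same limit. Since their speed is bounded, they all converge to the origin in the blow-up at that point. This contradicts Proposition \ref{prop:structure}(c).

\smallskip\noindent{\it Step 4. The blow-up at $(0,T)$ is $\Sigma^*$.}

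Let $\tN_{\rt_k}\to\Sigma$. By \eqref{eq:trap}, we may assume that $\beta$ converges to a point or to a geodesic arc on which $r\ge1$, with $r$ and $\varphi$ strictly increasing.

In the second case, \eqref{eq:thetaP} and \eqref{eq:Wto0} give $0<\varphi(P)<\theta_P\le\pi/12$ in the limit. Then $\gamma$ converges, on bounded arclength intervals, to a curved geodesic oriented counterclockwise. Since $\gamma$ can end only where $\varphi=0$, it would leave the sector $\{\varphi<\eps_j\}$. This contradicts \eqref{eq:trap}.

So $\beta$ shrinks to a point. By Lemma \ref{lem:identify}, $a\to\ah$ and $\alpha\to\alh$. Moreover $\theta_P\to0$, and $\gamma$ ends with a vertical tangent. Hence its length diverges, and it converges on bounded arclength intervals to the half-line $\{x_1\ge\ah,\ x_2=0\}$. So does its mirror image.

We have now found all the branches at the two vertices $(\pm\ah,0)$. Any other edge of $\Sigma$ would be a line through the origin or a closed curve winding around it. This is impossible, because $\Sigma$ contains the $x_1$-axis. Hence $\Sigma=\Sigma^*$, for every sequence $\rt_k$. Since the tangent at $Q$ is vertical, we also obtain
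\begin{equation}\label{eq:Q}
|Q|\to+\infty\qquad\text{as }\rt\to+\infty .
\end{equation}

\smallskip\noindent{\it Step 5. The singularity is of type II.}

We return to the original variables and write $Q=(q(t),0)$. Suppose that $|\kappa|\le C/\sqrt{T-t}$. Since $|q'|=|\kappa(Q)|$, the function $q$ has a limit $q_T$, and $|q-q_T|\le C\sqrt{T-t}$. By \eqref{eq:Q}, $q_T>0$.

All junctions tend to the origin. So, from some time $t_0$ on, the segment $[q_T/3,2q_T/3]\times\{0\}$ lies inside the right-hand region with three corners, away from the junctions. Let $k=3\pi/q_T$, and for $q_T/3\le x_1\le2q_T/3$ set
\[
w(x_1,t)=\delta e^{-2k^2t}\sin\big(k(x_1-q_T/3)\big).
\]
For small $\delta>0$ the set $\{|x_2|\le w\}$ lies in this region at time $t_0$. Where $w>0$ we have $w_t<w_{x_1x_1}\le w_{x_1x_1}/(1+w_{x_1}^2)$. By the comparison principle the set stays in the region until time $T$. But the area of the region is $\pi(T-t)$, which tends to zero. This contradiction completes the proof.
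\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} U. Abresch, J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986), 175--196.
\bibitem{BK} R. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{BS} Y. Bao, L. Sarnataro, \emph{On the Gage--Hamilton--Grayson theorem for free boundary curves}, arXiv:2610.09557.
\bibitem{BN} G. Bellettini, M. Novaga, \emph{Curvature evolution of nonconvex lens-shaped domains}, J. Reine Angew. Math. 656 (2011), 17--46.
\bibitem{Br} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.
\bibitem{BR} L. Bronsard, F. Reitich, \emph{On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation}, Arch. Rational Mech. Anal. 124 (1993), 355--379.
\bibitem{CL} J.-E. Chang, Y.-K. Lue, \emph{Uniqueness of regular shrinkers with 2 closed regions}, arXiv:1901.10315.
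\bibitem{CG} X. Chen, J.-S. Guo, \emph{Self-similar solutions of a 2-D multiple-phase curvature flow}, Phys. D 229 (2007), 22--34.
\bibitem{CS} O. Chodosh, F. Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. 170 (2021), 3601--3657.
\bibitem{Ec} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem{GH} M. Gage, R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.
\bibitem{GMP} M. G\"o{\ss}wein, J. Menzel, A. Pluda, \emph{Existence and uniqueness of the motion by curvature of regular networks}, Interfaces Free Bound. 25 (2023), 109--154.
\bibitem{Gr} M. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. 26 (1987), 285--314.
\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
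\bibitem{INS} T. Ilmanen, A. Neves, F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019), 39--89.
\bibitem{KS} N. V. Krylov, M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Math. USSR-Izv. 16 (1981), 151--164.
\bibitem{LW} H. Li, B. Wang, \emph{The extension problem of the mean curvature flow (I)}, Invent. Math. 218 (2019), 721--777.
\bibitem{Lo} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes, 1965.
\bibitem{MNP17} C. Mantegazza, M. Novaga, A. Pluda, \emph{Motion by curvature of networks with two triple junctions}, arXiv:1606.08011.
\bibitem{MNP22} C. Mantegazza, M. Novaga, A. Pluda, \emph{Type-0 singularities in the network flow -- Evolution of trees}, arXiv:2207.03879.
\bibitem{MNPS} C. Mantegazza, M. Novaga, A. Pluda, F. Schulze, \emph{Evolution of networks with multiple junctions}, Ast\'erisque 452 (2024); arXiv:1611.08254.
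\bibitem{MNT} C. Mantegazza, M. Novaga, V. M. Tortorelli, \emph{Motion by curvature of planar networks}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 235--324.
\bibitem{PP} A. Pluda, M. Pozzetta, \emph{On the uniqueness of nondegenerate blowups for the motion by curvature of networks}, arXiv:2204.11675.
\bibitem{SS} O. C. Schn\"urer et al., \emph{Evolution of convex lens-shaped networks under the curve shortening flow}, Trans. Amer. Math. Soc. 363 (2011), 2265--2294.
\bibitem{Sc} F. Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. 690 (2014), 163--172.
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.
\bibitem{Wh} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.
\end{thebibliography}

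\end{document}
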